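\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cis}{\operatorname{cis}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Fitting noisy distances in three dimensions,\\ and a barrier in four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given all pairwise distances among $n$ objects, we want points in $\R^k$ that minimize the largest
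additive error in a distance. We give a polynomial-time $O(\log^5 n)$-approximation in $\R^3$, with a
ratio independent of the spread of the distances. We also show that three dimensions is the limit:
for every fixed $k\ge4$ and $\eta>0$, approximation within $n^{1/8-\eta}$ is NP-hard. Both results
start from the method of \citet{Majhi2026} for the planar Gromov--Hausdorff distance, in which a frame
pins the long directions and the rest is read in windows, with one reflection sign per window. In
$\R^3$ the windows rotate as well as reflect. Their rotations can be reconciled under any consistent
choice of signs, because the windows are arranged along a line. In $\R^4$ they can be arranged over a
plane, and choosing the signs becomes a discrepancy problem.
\end{abstract}

\smallskip
\noindent\textbf{ACM CCS:} Theory of computation $\rightarrow$ Computational geometry;
Theory of computation $\rightarrow$ Approximation algorithms analysis.

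\section{Introduction}
\label{sec:intro}

Can a table of noisy distances be turned back into points in space, with an error comparable to the
noise? We show that in $\R^3$ it can, up to a polylogarithmic factor (Theorem~\ref{thm:main}). From
$\R^4$ on, a polynomial loss is unavoidable unless $\mathrm{P}=\mathrm{NP}$ (Theorem~\ref{thm:hard}).

The input is a set $X$ of $n\ge2$ points and a symmetric table $d$ of nonnegative rationals with zero
diagonal. The \emph{error}, or \emph{additive distortion}, of a map $F:X\to\R^k$ is
$\max_{x,y}\bigl|\,|F(x)-F(y)|-d(x,y)\bigr|$, where $|\cdot|$ is the Euclidean norm. Let $\opt_k(d)$ be
the least possible error. Computing it is the $\ell_\infty$ form of multidimensional scaling. For $k=3$
it models the recovery of a molecule or a sensor network from distance measurements of bounded error.

Exact data are handled by factoring a Gram matrix. Noise is harder, because a point close to the line
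through two others can move by about $\sqrt{\mu D}$ while distances of size $D$ change by only $\mu$
\citep{ATV2001}. Locating every point from one global set of anchors therefore loses a factor that
grows with $D/\mu$. This raises two questions. \textbf{(Q1)} Does $\opt_3$ have a polynomial-time
approximation whose ratio is subpolynomial in $n$ and independent of the distances? \textbf{(Q2)} If
so, does the same hold in higher fixed dimensions?

\paragraph{Prior work.}
On the line, \citet{HIL2003} gave a $2$-approximation and proved hardness within a smaller constant.
\citet{Badoiu2003} obtained a constant factor in the rectilinear plane. \citet{BDHI2006} obtained one
in the Euclidean plane, in time quasi-polynomial in $n$ and the spread. These planar algorithms
already work along a diameter and resolve local reflections. In higher fixed dimension,
\citet{SWW2017} obtain an error of the square-root type described above. See \citet{BCHJL2023} for a
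recent account of the area. For \emph{multiplicative} distortion, polynomial factors are NP-hard in
every fixed dimension \citep{BCIS2005,MS2010}, but those results do not concern additive error. If the
objective is the number of wrong distances, there is an approximation scheme in every fixed dimension
\citep{Fan2026}. We know of no published answer to Q1 or Q2.

Our starting point is the work of \citet{Majhi2026}, who compares two given planar point sets. There
a diameter pair fixes one coordinate up to the noise, the other coordinate is read in local windows,
and 2-SAT selects a reflection for each window. That paper does not consider the fitting problem.

\paragraph{Our contribution.}
The answer to Q1 is yes, and the answer to Q2 is no in every dimension $k\ge4$. The algorithm has four
steps.
\begin{enumerate}[leftmargin=*]
\item \emph{Frame.} A diameter pair determines the first coordinate (Lemma~\ref{lem:frame}). What
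remains is a configuration in the transverse plane. Its inner products are known with an error that
grows with the distance between the points involved.
\item \emph{Signs.} Parity equations tie together the orientations of windows that constrain each
other. Any solution, correct or not, makes a certain complex semidefinite program feasible
(Lemma~\ref{lem:sdp}).
\item \emph{Phases.} The program assigns a complex line to each pair of points. We choose a unit
vector on each line so that nearby choices agree (Lemmas~\ref{lem:coarse} and~\ref{lem:fine}). This is
possible because the frame leaves a one-dimensional arrangement of windows.
\item \emph{Assembly.} Projection gives a planar vector for each pair, and a convex program turns these
vectors into points (Lemmas~\ref{lem:project} and~\ref{lem:assemble}).
\end{enumerate}
The frame and the local signs follow \citet{Majhi2026}. The analysis averages over the random
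partitions of \citet{FRT2004}, in the spirit of the extension method of \citet{LN2005}. Relaxing
unknown angles to complex unit vectors is familiar from angular synchronization \citep{Singer2011}.
The hardness proof uses Hadamard matrices to amplify a discrepancy gap, an idea of \citet{CNN2011}.

\paragraph{Main result.}
A deterministic polynomial-time algorithm finds a map $X\to\R^3$ of error $O(\log^5n)\cdot\opt_3(d)$.
For each fixed $k\ge4$ and $\eta>0$, approximating $\opt_k(d)$ within $n^{1/8-\eta}$ is NP-hard. We do
not obtain a constant factor in $\R^3$, and we do not rule one out.

\paragraph{Organization.}
Section~\ref{sec:hard} proves the hardness result and is independent of the rest.
Section~\ref{sec:frame} introduces the frame and the windows. Sections~\ref{sec:signs}
and~\ref{sec:phases} choose the signs and the phases. Section~\ref{sec:main} states the algorithm and
proves its guarantee, and Section~\ref{sec:open} closes with open questions. We identify $\R^2$ with
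$\C$ and write $\cis\theta=\cos\theta+\sqrt{-1}\,\sin\theta$.

\section{The obstruction in dimension four}
\label{sec:hard}

Attach a transverse segment of length $H$ to each site of a planar grid in $\R^4$. Up to additive
error $O(1)$, distances reveal the angle between two segments only when their sites are within about
$H^2$ of each other. We divide the grid into layers of that thickness and make each layer twist
relative to the previous one. The size of each twist is prescribed, but its direction is a free sign.
No layer can turn quickly, so the signed twists must nearly cancel.

\begin{theorem}[Hardness from dimension four]
\label{thm:hard}
Fix $k\ge4$ and $\eta>0$. Unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm approximates
$\opt_k(d)$ within a factor $n^{1/8-\eta}$. This holds even if $d$ is a metric whose distances are
integers bounded by a polynomial in $n$.
\end{theorem}

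We reduce from positive one-in-three SAT, which is NP-complete \citep{Schaefer1978}. Each clause lists
three distinct variables, of which exactly one must be true.

\begin{lemma}[Signed sums]
\label{lem:sums}
From a formula of size $N$ and an integer $H\ge1$ one can construct, in time polynomial in $N$ and $H$,
vectors $a^1,\dots,a^t\in\{0,\pm1\}^m$ with $m,t\le N^{O(1)}H^2$ and the following properties.
\begin{enumerate}[label=(\roman*)]
\item If the formula is satisfiable, some $s\in\{\pm1\}^m$ has $|\sum_{l\le l'}a^c_ls_l|\le4$ for all
$c$ and $l'$.
\item Otherwise, every $s\in\{\pm1\}^m$ has $|\ip{a^c}{s}|>H$ for some $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add a variable $x_0$, and replace each of the $J$ clauses $\{x,y,z\}$ by the linear form $x_0+x+y+z$
in $\pm1$ variables. The formula is satisfiable exactly when all forms can vanish simultaneously,
since we may normalize $x_0=1$. A nonzero value has absolute value at least $2$.

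Let $r\in[JH^2,2JH^2)$ be a power of two. Take $r$ disjoint copies of the variables, listed copy by
copy, and a Hadamard matrix of order $r$. For each clause and each row of the matrix, form the signed
sum of the $r$ copies of that clause's form, with signs given by the row. This yields $t=Jr$
coefficient vectors.

For (i), use a satisfying assignment in every copy. Complete copies contribute $0$ to a prefix sum,
and one partial copy contributes at most $4$. For (ii), each copy has a nonzero form. Orthogonality of
the Hadamard matrix gives $\sum_c\ip{a^c}{s}^2\ge r\cdot4r$, so some term is at least $4r/J>H^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Constants in this proof may depend on $k$. Apply Lemma~\ref{lem:sums} with $H$ large, and put $L=mH$.

\emph{The instance.}
The \emph{sites} are the integer points $(i,j)$ with $0\le i\le tL$ and $0\le j\le(m+1)H$. For
$1\le l\le m$ define the twist $A_l$ by $A_l(0)=0$ and
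\[
A_l(i)-A_l(i-1)=a^c_l/H\qquad\text{for }(c-1)L<i\le cL .
\]
The site $(i,j)$ carries the following points:
\begin{itemize}[leftmargin=*,nosep]
\item a \emph{hub};
\item a \emph{tip of layer $l$}, for each $l\in\{0,\dots,m\}$ with $lH\le j\le(l+1)H$;
\item a \emph{tip of marker $l$}, if $j=lH$ with $1\le l\le m$.
\end{itemize}
Each of these points $x$ has the base position $b(x)=(Hi,Hj,0,\dots,0)\in\R^{k-2}$. Add $k-2$
\emph{anchors}, whose base positions are $R$ times the standard basis vectors, with $R=H(tL+(m+1)H)$.

For tips $x,y$ in columns $i,i'$, put $i_0=\min(i,i')$ and
\[
g(x,y)=\begin{cases}
1&\text{if they belong to the same layer or the same marker},\\
\cos A_l(i_0)&\text{if they belong to layers $l-1$ and $l$},\\
\sin A_l(i_0)&\text{if they belong to layer $l$ and marker $l$},\\
0&\text{otherwise}.
\end{cases}
\]
Put $g(x,y)=0$ if $x$ or $y$ is not a tip, and define
\[
d_0(x,y)^2=|b(x)-b(y)|^2+H^2\bigl(g(x,x)+g(y,y)-2g(x,y)\bigr).
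\]
For $x\ne y$, let $d(x,y)$ be $30$ plus an integer within $1$ of $d_0(x,y)$. The number of points is
$n=O(tm^2H^2)\le N^{O(1)}H^8$, and all distances are polynomial in $n$.

\emph{Satisfiable formulas.}
Take $s$ from Lemma~\ref{lem:sums}(i), and put $\theta_l(i)=\sum_{l'\le l}s_{l'}A_{l'}(i)$. Each
$\theta_l$ changes by at most $4/H$ per column. In $\R^{k-2}\times\C$, place hubs and anchors at
$(b(x),0)$. Place a tip at $(b(x),H\cis\theta)$, where $\theta=\theta_l(i)$ for layer $l$ and
$\theta=\theta_{l-1}(i)+s_l\pi/2$ for marker $l$.

Consider two tips whose sites are at distance $\gamma$ in the integer grid. We claim that the cosine
of their angle differs from $g(x,y)$ by at most $4\gamma/H$. In the first three cases of the
definition of $g$, and for layer $l-1$ against marker $l$, the two numbers agree when both angles are
evaluated in column $i_0$. This gives the claim in those cases. In all other cases the tips are at
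least $H$ rows apart, and the claim is trivial.

The squared distance therefore differs from $d_0^2$ by at most $8H\gamma$, while the distance is at
least $H\gamma$. So the distance is within $8$ of $d_0$. Pairs that involve a hub or an anchor are
exact. Hence $\opt_k(d)\le39$. Moreover $d$ exceeds a Euclidean distance by an amount in $[21,39]$, so
it is a metric.

\emph{Unsatisfiable formulas.}
Suppose $F$ has error at most $\eps H$, where $\eps>0$ is a small constant and $\eps H\ge31$. Then $F$
fits $d_0$ within $2\eps H$. Translate the hub of site $(0,0)$ to the origin, and let
$w_1,\dots,w_{k-2}$ be the images of the anchors divided by $R$. All distances are $O(R)$, so
polarization gives
\[
\ip{w_\nu}{w_{\nu'}}=\mathbf 1_{\nu=\nu'}+O(\eps H/R),\qquad
\ip{F(x)-F(y)}{w_\nu}=b_\nu(x)-b_\nu(y)+O(\eps H).
\]
Thus the $w_\nu$ are independent, and the projection of $F(x)-F(y)$ onto their span has length
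$|b(x)-b(y)|+O(\eps H)$. Let $v(x)\in\C$ be the component of $F(x)$ orthogonal to that span. For points
at equal or adjacent sites all these lengths are $O(H)$, so
\[
|v(x)-v(y)|^2=H^2\bigl(g(x,x)+g(y,y)-2g(x,y)+O(\eps)\bigr).
\]
For a tip $x$ with hub $x^\circ$, put $\xi(x)=(v(x)-v(x^\circ))/H$. Polarizing again, we find that the
real inner product of $\xi(x)$ and $\xi(y)$ is $g(x,y)+O(\eps)$ for tips at equal or adjacent sites.

Choose $\eps$ so small that adjacent tips of one layer, or of one marker, differ in angle by at most
$0.1$. The angle changes around a grid square then sum to zero. So the angles in layer $l$ lift to a
real function $\phi_l(i,j)$ that changes by at most $0.1$ between adjacent sites.

On row $lH$, the vectors of layer $l-1$ and marker $l$ are nearly orthonormal. Their orientation
$s_l\in\{\pm1\}$ is constant along the row. The vector of layer $l$ has inner products
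$\cos A_l+O(\eps)$ and $\sin A_l+O(\eps)$ with these two. For small $\eps$ it follows that
\[
\phi_l(i,lH)-\phi_{l-1}(i,lH)-s_lA_l(i)
\]
is within $0.1$ of a multiple of $2\pi$. This expression changes by at most $0.2+1/H$ per column, so
the multiple does not depend on $i$.

Fix $c$. Let $G_l^-$ and $G_l^+$ be the increases of $\phi_l$ from column $(c-1)L$ to column $cL$,
along the bottom and top rows of layer $l$. Then
\[
|G_l^\pm|\le0.1L,\qquad |G_l^+-G_l^-|\le0.2H,\qquad |G_l^--G_{l-1}^+-m\,s_la^c_l|\le0.2 .
\]
Summing over the layers gives
\[
m\,|\ip{a^c}{s}|\le0.2\,mH+0.2\,(m+1)H+0.2\,m<mH .
\]
This holds for every $c$, contradicting Lemma~\ref{lem:sums}(ii). Hence $\opt_k(d)>\eps H$.

\emph{The gap.}
If $H$ is a sufficiently large fixed power of $N$, then $\eps H/39>n^{1/8-\eta}$. Finally, if $d$ is not
a metric, the formula is unsatisfiable. So the approximation algorithm is only needed on metrics.
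\end{proof}

\section{Frames and windows}
\label{sec:frame}

From now on $k=3$. The algorithm guesses an upper bound $\mu$ on $\opt_3(d)$. We rescale so that
$\mu=1$, and fix for the analysis a map $P:X\to\R^3$ of error at most $1$. Put $\Lambda=\log_2n$. The
notation $a\lesssim b$ means that $a$ is at most an absolute constant times $b$.

Let $\delta$ be the shortest-path metric of the complete graph on $X$ with edge lengths $d+1$. For
$x\ne y$ we have
\[
\max\{1,|P(x)-P(y)|\}\le\delta(x,y)\le d(x,y)+1\le|P(x)-P(y)|+2 .
\]
In particular $|\delta-d|\le1$, so it suffices to fit $\delta$. If the diameter $D$ of $\delta$ is at
most $4$, a constant map has error $O(1)$. We therefore assume $D>4$.

A \emph{pair} is an ordered pair $e=(x,y)$ of distinct points. For a function $F$ on $X$ we write
$F_e=F(y)-F(x)$. We put $\delta_e=\delta(x,y)$, and let $\delta(e,f)$ be the $\delta$-diameter of the
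points of two pairs $e$ and $f$. Note that $\delta(e,f)\le\delta(e,a)+\delta(a,f)$ for every pair $a$.

\begin{lemma}[Frame]
\label{lem:frame}
One can compute a function $u:X\to\R$ and numbers $g(e,f)$, with $g(e,e)=\delta_e^2-u_e^2$, such that
some $v:X\to\R^2$ satisfies, for all pairs $e,f$,
\[
|g(e,f)-\ip{v_e}{v_f}|\le c_0\,\delta(e,f),\qquad
|u_e|+|v_e|\lesssim\delta_e\lesssim|u_e|+|v_e|+1 .
\]
Here $c_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Choose $x_0,x_1$ with $\delta(x_0,x_1)=D$. We may assume that $P(x_0)=0$ and $P(x_1)=(D',0,0)$, where
$D-2\le D'\le D$. Write $P=(P_1,v)$ and put
\[
u(x)=\frac{\delta(x_0,x)^2-\delta(x_1,x)^2+D^2}{2D}.
\]
The same formula with the distances of $P$ gives $P_1(x)$. The two numerators are $O(D^2)$ and differ
by $O(D)$, so $u=P_1+O(1)$. This gives the bounds on $\delta_e$. It also shows that
\[
q(x,y):=\delta(x,y)^2-(u(x)-u(y))^2=|v(x)-v(y)|^2+O(\delta(x,y)).
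\]
For $e=(x,y)$ and $f=(x',y')$, take $g(e,f)=\frac12\bigl(q(x,y')+q(y,x')-q(x,x')-q(y,y')\bigr)$.
\end{proof}

\paragraph{Heights.}
Put $h_e=\sqrt{\max\{g(e,e),0\}}$. The \emph{height} $\sigma_e$ is the least power of $16$ whose square
is at least $g(e,e)+(c_0+1)\delta_e$. It can be computed from the input, and it satisfies
\begin{equation}
\label{eq:height}
|v_e|^2+\delta_e\le\sigma_e^2\lesssim|v_e|^2+\delta_e,\qquad h_e\le\sigma_e\lesssim\delta_e .
\end{equation}
Define
\[
w(e,f)=\frac{\delta(e,f)}{\sigma_e\sigma_f},\qquad W(e,f)=w(e,e)+w(e,f)+w(f,f).
\]
Fix a small absolute constant $c_1>0$. If $W(e,f)\le c_1$, then $|v_e|\gtrsim\sigma_e$ and
$h_e=|v_e|(1+O(W(e,f)))$, and likewise for $f$. In that case $g(e,f)/(h_eh_f)$ is within $O(W(e,f))$ of
the cosine of the angle $\theta(e,f)\in(-\pi,\pi]$ from $v_e$ to $v_f$. Truncating this ratio to
$[-1,1]$ and taking the arccosine gives a computable number
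\begin{equation}
\label{eq:angle}
\alpha(e,f)=|\theta(e,f)|+O\bigl(\sqrt{W(e,f)}\bigr).
\end{equation}

\paragraph{Trees.}
The remaining notions in this section are used only in the analysis. A \emph{tree} $T$ is a sequence of
partitions of $X$, each refining the next, that starts with singletons at level $0$ and ends with
$\{X\}$. A \emph{cell} $C$ of level $j$ has \emph{size} $L_C=2^j$ and is required to have
$\delta$-diameter at most $L_C$. Cells on different levels count as distinct, and $C^+$ denotes the
parent of $C$. We write $e\subset C$ if both points of $e$ lie in $C$.

Let $C(e)$ be the lowest cell containing $e$, and $C(e,f)$ the lowest cell containing $e$ and $f$.
Define $w_T$ and $W_T$ like $w$ and $W$, with $L_{C(e,f)}$ in place of $\delta(e,f)$. Then $w\le w_T$.
\citet{FRT2004} construct a distribution on trees in which the lowest cell containing two distinct
points $x,y$ has expected size $O(\log n)\,\delta(x,y)$. We fix this distribution. It satisfies
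\begin{equation}
\label{eq:frt}
\E\,L_{C(e,f)}\lesssim\Lambda\,\delta(e,f),\qquad \E\,W_T(e,f)\lesssim\Lambda\,W(e,f).
\end{equation}

\begin{definition}[Windows and references]
For a cell $C$ and any pair $e$, let $\lambda_C(e)$ be the size of the lowest ancestor of $C$, possibly
$C$ itself, that contains $e$. The \emph{window} of $C$ is the family of vectors
$v_e^C=v_e/\lambda_C(e)$, indexed by all pairs.

Put $\eps_C^*=\min_e\lambda_C(e)/\sigma_e$. The \emph{reference} $p_C$ and the \emph{precision}
$\eps_C$ are defined from the root down. If $C$ is the root or $\eps_C^*\le\eps_{C^+}/2$, let $p_C$
attain the minimum and put $\eps_C=\eps_C^*$. Otherwise $C$ inherits both from $C^+$.
\end{definition}

Thus a window contains distant pairs too, scaled down by their distance. Since
$\lambda_C\le\lambda_{C^+}\le2\lambda_C$, we have
\begin{equation}
\label{eq:ref}
\lambda_C(p_C)/\sigma_{p_C}\le\eps_C\le2\eps_C^* .
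\end{equation}
In particular,
\begin{equation}
\label{eq:ref2}
\eps_C\le2L_C/\sigma_e\quad\text{and}\quad\sigma_{p_C}\ge\sigma_e/2\qquad\text{whenever }e\subset C .
\end{equation}
Going down the tree, the precision either stays the same or drops by a factor of at least $2$. The
reference can change only when the precision drops.

\section{Locality and signs}
\label{sec:signs}

The algorithm has one variable $s(e,f)\in\{\pm1\}$ for each ordered choice of two pairs. It is a guess
for the sign of $\det(v_e,v_f)$, where the sign of $0$ is taken to be $+1$. The variables are
constrained through the identity
\[
\det(v_e,v_f)\det(v_a,v_b)=\ip{v_e}{v_a}\ip{v_f}{v_b}-\ip{v_e}{v_b}\ip{v_f}{v_a}.
\]
By Lemma~\ref{lem:frame}, each inner product on the right lies in a known interval. If the right side
is strictly positive throughout the product of these four intervals, we impose $s(e,f)s(a,b)=1$. If it
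is strictly negative throughout, we impose $s(e,f)s(a,b)=-1$. The test needs only the sixteen corners.

The true signs satisfy these \emph{parity equations}. So we can find a solution $s$ in polynomial time,
and we fix any one. Define
\[
t(e,f)=s(e,f)\operatorname{sign}\det(v_e,v_f).
\]
Whenever an equation is imposed, $t(e,f)=t(a,b)$.

Fix a tree. In the window of a cell $C$, let $v_{a_C}^C$ be a longest vector, and let $v_{b_C}^C$ be a
vector farthest from its line. Call that distance $\beta_C$, and put $\tau_C=t(a_C,b_C)$. The
\emph{breadth} of two pairs in $C$ is
\[
\kappa_C(e,f)=\min\{|v_e^C|,|v_f^C|\}\cdot|\sin\theta(e,f)|,
\]
taken to be $0$ if either vector vanishes. Note that $\kappa_C(a_C,b_C)=\beta_C$ and that
$\kappa_C\le2\beta_C$.

\begin{lemma}[One sign per window]
\label{lem:link}
There is an absolute constant $C_1$ such that $\kappa_C(e,f)\ge C_1/\sqrt{L_C}$ implies $t(e,f)=\tau_C$.
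\end{lemma}

\begin{proof}
Write $L=L_C$, $\kappa=\kappa_C(e,f)$, $\rho=\max\{|v_e^C|,|v_f^C|\}$ and $m=|v_{a_C}^C|$. For any pairs
$a,b$ we have $\delta(a,b)\le\max\{\lambda_C(a),\lambda_C(b)\}$. So, after division by
$\lambda_C(a)\lambda_C(b)$, the interval for $\ip{v_a}{v_b}$ has length at most $2c_0/L$.

Apply the identity to $(e,f)$ and $(a_C,b_C)$, with the vectors scaled as in the window. The left side
has absolute value $\rho\kappa\cdot m\beta_C\ge\rho mC_1^2/(2L)$. Moving the inner products within
their intervals changes the right side by at most $8c_0\rho m/L+8c_0^2/L^2$. Since
$\rho m\ge\kappa^2\ge C_1^2/L$, this is the smaller of the two quantities when $C_1$ is large. So a
parity equation joins $s(e,f)$ and $s(a_C,b_C)$.
\end{proof}

The sign can therefore change between a cell and its parent only where the window is almost flat. At
such a place a reflection is hard to detect. The next lemma shows that any number of these reflections
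together cause only a bounded error.

\begin{lemma}[Reflections]
\label{lem:reflect}
For each tree there are orthogonal maps $R_C$ of $\R^2$, with $\det R_C=\tau_C$, that have the following
property. Let $A$ be an ancestor of $C$, put $U=R_A^{-1}R_C$, and let $e\subset C$ and $f\subset A$. Then
\[
|Uv_e-v_e|\lesssim\sqrt{L_A},\qquad
|Uv_f-v_f|\lesssim L_A/\sqrt{L_C},\qquad
|\ip{Uv_e-v_e}{v_f}|\lesssim L_A .
\]
\end{lemma}

\begin{proof}
For each pair $p$ fix a unit vector orthogonal to $v_p$, and let $\nu_C$ be the one for $p_C$. At the
root choose any map with the required determinant. Put $R_C=R_{C^+}$ if $\tau_C=\tau_{C^+}$. Otherwise
call $C$ a \emph{flip}, and put $R_C=R_{C^+}F_C$ with $F_C=I-2\nu_C\nu_C^{\mathsf T}$.

\emph{Step 1: the window of a flip is flat.}
We claim that a flip $C$ satisfies
\begin{equation}
\label{eq:flat}
|\ip{\nu_C}{v_a}|\lesssim\lambda_C(a)/\sqrt{L_C}\qquad\text{for every pair }a .
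\end{equation}
Write $L=L_C$. Passing from $C^+$ to $C$ multiplies each window vector by $1$ or $2$. Thus
$\beta_{C^+}\le\kappa_C(a_{C^+},b_{C^+})$, and this is less than $C_1/\sqrt L$ by Lemma~\ref{lem:link}.
So the window of $C$ lies within $O(1/\sqrt L)$ of a line through the origin.

Let $m$ be the greatest length in this window, and write $p=p_C$. By \eqref{eq:height} and
\eqref{eq:ref},
\[
m\le1/\eps_C^*\le2\sigma_p/\lambda_C(p)\lesssim|v_p^C|+1/\sqrt L .
\]
If $m\lesssim1/\sqrt L$, the claim is immediate. Otherwise $|v_p^C|\gtrsim m$. Any two window vectors
have determinant $O(m/\sqrt L)$, so each is within $O(1/\sqrt L)$ of the line of $v_p$. This proves
\eqref{eq:flat}.

\emph{Step 2: displacements.}
Write $U=F_1\cdots F_J$, where the factors belong to the flips strictly below $A$ on the way to $C$.
Let $L_1>\dots>L_J$ be their sizes and $\nu_1,\dots,\nu_J$ their normals. For every vector $y$ we have
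$|Uy-y|\le\sum_j|F_jy-y|$. By \eqref{eq:flat}, the $j$th term is $O(\sqrt{L_j})$ for $y=v_e$ and
$O(L_A/\sqrt{L_j})$ for $y=v_f$. Summing the two geometric series gives the first two bounds.

\emph{Step 3: inner products.}
Put $y_j=F_{j+1}\cdots F_Jv_e$, so that $Uv_e-v_e=\sum_j(F_j-I)y_j$. The argument of Step~2 gives
$|y_j-v_e|\lesssim\sqrt{L_j}$. With \eqref{eq:flat}, this yields $|\ip{\nu_j}{y_j}|\lesssim\sqrt{L_j}$.
Hence
\[
|\ip{Uv_e-v_e}{v_f}|\lesssim\sum_j\sqrt{L_j}\,|\ip{\nu_j}{v_f}| .
\]
Group the flips by precision. Within a group the normal is constant and the sizes decrease
geometrically. Let $B_1,B_2,\dots$ be the largest flips of the successive groups. It suffices to bound
the sum of the numbers $x_i=\sqrt{L_{B_i}}\,|\ip{\nu_{B_i}}{v_f}|$. By \eqref{eq:flat}, $x_1\lesssim L_A$.

Write $B=B_i$, $B'=B_{i+1}$ and $p=p_B$. We claim that the sine of the angle between $\nu_B$ and
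$\nu_{B'}$ is $O(\eps_B/\sqrt{L_{B'}})$. By \eqref{eq:height} there are two cases. If
$|v_p|\gtrsim\sigma_p$, apply \eqref{eq:flat} at $B'$ to the pair $p$, and use
$\lambda_{B'}(p)\le\eps_B\sigma_p$. If instead $\sigma_p^2\lesssim\delta_p\le\lambda_B(p)$, then
$\eps_B\gtrsim\sqrt{L_B}$ by \eqref{eq:ref}, and the claim is trivial. It follows that
\[
x_{i+1}\le x_i/\sqrt2+O(\sigma_f\,\eps_{B_i}).
\]
By \eqref{eq:ref2}, $\sigma_f\,\eps_{B_i}\le2^{1-i}\sigma_f\,\eps_A\le2^{2-i}L_A$. Therefore
$\sum_ix_i\lesssim L_A$.
\end{proof}

Each tree thus gives a planar configuration, and we combine these into one solution of a convex
program. Complex inner products are linear in the first argument. The unknowns are vectors $z_e$ and
$\xi_e$ in a complex inner product space, and $C_2$ is a large absolute constant:
\begin{align}
|\xi_e|=1,\qquad |z_e-h_e\xi_e|^2&\le c_0\,\delta_e,\label{eq:s1}\\
|\operatorname{Re}\ip{z_e}{z_f}-g(e,f)|&\le C_2\Lambda\,\delta(e,f),\label{eq:s2}\\
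\bigl|\xi_f-\cis\bigl(s(e,f)\alpha(e,f)\bigr)\,\xi_e\bigr|^2&\le C_2\Lambda\,W(e,f)
\qquad\text{whenever }W(e,f)\le c_1.\label{eq:s3}
\end{align}
All constraints are linear in the Hermitian Gram matrix of the unknowns, so this is a semidefinite
program.

\begin{lemma}[Any consistent signs will do]
\label{lem:sdp}
The program \eqref{eq:s1}--\eqref{eq:s3} is feasible for every solution $s$ of the parity equations.
\end{lemma}

\begin{proof}
For a tree $T$, put $z_e^T=R_{C(e)}v_e\in\C$. Let $\xi_e^T$ be its direction, or $1$ if it vanishes.
These numbers satisfy \eqref{eq:s1}, because $(|v_e|-h_e)^2\le c_0\delta_e$. We show that they satisfy
\eqref{eq:s2} and \eqref{eq:s3} with right sides $O(L_{C(e,f)})$ and $O(W_T(e,f))$. The lemma then
follows from \eqref{eq:frt}, on regarding $z_e^T$ and $\xi_e^T$ as complex random variables with inner
product $\E[y\overline{y'}]$.

Let $A=C(e,f)$, $U=R_A^{-1}R_{C(e)}$ and $U'=R_A^{-1}R_{C(f)}$. The real inner product of $z_e^T$ and
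$z_f^T$ is $\ip{Uv_e}{U'v_f}$. It differs from $\ip{v_e}{v_f}$ by
\[
\ip{Uv_e-v_e}{v_f}+\ip{v_e}{U'v_f-v_f}+\ip{Uv_e-v_e}{U'v_f-v_f},
\]
which is $O(L_A)$ by Lemma~\ref{lem:reflect}. This is the required form of \eqref{eq:s2}.

Now let $W(e,f)\le c_1$, and write $\theta=\theta(e,f)$. By \eqref{eq:angle}, it suffices to show that
the angle from $z_e^T$ to $z_f^T$ is $t(e,f)\theta+O(\sqrt{W_T(e,f)})$ modulo $2\pi$. We treat the case
$\sigma_e\le\sigma_f$. The other case is the same with the roles exchanged, since breadth is symmetric.

Let $C$ be the cell between $C(e)$ and $A$ of size
\[
L=\max\{L_{C(e)},\,L_A\sigma_e/\sigma_f\},
\]
which is a power of two. Put $\gamma=\sqrt L/\sigma_e$, so that $\gamma^2\le W_T(e,f)$.
Lemma~\ref{lem:reflect} gives
\[
|z_e^T-R_Cv_e|\lesssim\sqrt L=\gamma\sigma_e,\qquad
|z_f^T-R_Cv_f|\lesssim\sqrt{L_A}+L_A/\sqrt L\lesssim L_A/\sqrt L\le\gamma\sigma_f .
\]
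So the angle from $z_e^T$ to $z_f^T$ is $\tau_C\theta+O(\gamma)$. Both $v_e^C$ and $v_f^C$ have length
$\gtrsim\sigma_e/L$, and hence $\kappa_C(e,f)\gtrsim|\sin\theta|/(\gamma\sqrt L)$. If $|\sin\theta|$
exceeds a suitable constant times $\gamma$, Lemma~\ref{lem:link} gives $\tau_C=t(e,f)$. Otherwise
$\theta$ and $-\theta$ differ by $O(\gamma)$ modulo $2\pi$, and the sign does not matter.
\end{proof}

\section{Phases}
\label{sec:phases}

Fix any solution of the program. Let $\chi(e,f)=\min_\phi|\xi_e-\cis(\phi)\xi_f|$ be the distance
between the complex lines of $\xi_e$ and $\xi_f$. It satisfies the triangle inequality. By
\eqref{eq:s3}, and trivially when $W(e,f)>c_1$,
\begin{equation}
\label{eq:chi}
2-2|\ip{\xi_e}{\xi_f}|=\chi(e,f)^2\lesssim\Lambda\,W(e,f).
\end{equation}
We want to multiply each $\xi_e$ by a phase so that the inner products themselves, and not only their
absolute values, are close to $1$. We first do this up to a constant angle and then refine the result.

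Both steps use a standard property of the cyclic products of \citet{Bargmann1964}. Suppose that
$y_1,\dots,y_J$ are unit vectors, with $J$ bounded, all within a small distance $\gamma$ of the complex
line of $y_1$. Then, with $y_{J+1}=y_1$,
\begin{equation}
\label{eq:polygon}
\sum_j\arg\ip{y_j}{y_{j+1}}=O(\gamma^2)\pmod{2\pi}.
\end{equation}
Indeed, the sum is unchanged modulo $2\pi$ when a vector is multiplied by a phase. So we may assume
that each $\ip{y_j}{y_1}$ is positive. Then each $\ip{y_j}{y_{j+1}}$ is $1+O(\gamma^2)$.

\paragraph{Passing to the line.}
For $e=(x,y)$, let $I_e=[u(x)-\delta_e,\,u(x)+\delta_e]$. Let $\delta^\flat(e,f)$ be the length of the
convex hull of $I_e\cup I_f$. It satisfies the triangle inequality, and $\delta^\flat\lesssim\delta$.
Put $r=c_2/\Lambda$, where $c_2>0$ is a small absolute constant. Write $e\sim f$ if
\[
\delta^\flat(a,b)\le r\,\sigma_a\sigma_b\qquad\text{for all }a,b\in\{e,f\},
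\]
and call $e$ \emph{sharp} if $e\sim e$. There is an absolute $c_3>0$ such that $W(e,f)\le c_3r$ implies
$e\sim f$.

\begin{lemma}[Only the first coordinate matters]
\label{lem:line}
If $e$ and $f$ are sharp and $\delta^\flat(e,f)\le10r\,\sigma_e\sigma_f$, then
$\chi(e,f)^2\lesssim\Lambda r=c_2$.
\end{lemma}

\begin{proof}
Let $x$ and $x'$ be the first points of $e$ and $f$. If $|v(x)-v(x')|\le\delta^\flat(e,f)$, then
$\delta(e,f)\lesssim\delta^\flat(e,f)$ by Lemma~\ref{lem:frame}. So $W(e,f)\lesssim r$, and
\eqref{eq:chi} applies.

Otherwise the pair $p=(x,x')$ has $\sigma_p\ge|v_p|>\delta^\flat(e,f)\gtrsim\sigma_e$. Moreover
$\delta(e,p)\lesssim|v_p|\le\sigma_p$. Hence $w(e,p)$ and $w(p,p)$ are $O(1/\sigma_e)$. By
\eqref{eq:height}, $1/\sigma_e\lesssim w(e,e)\le r$. Thus $W(e,p)\lesssim r$, and in the same way
$W(f,p)\lesssim r$. Apply \eqref{eq:chi} twice.
\end{proof}

\begin{lemma}[Coarse phases]
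\label{lem:coarse}
One can compute unit multiples $\zeta_e$ of the vectors $\xi_e$ such that
$|\arg\ip{\zeta_e}{\zeta_f}|\le1$ whenever $e\sim f$.
\end{lemma}

\begin{proof}
Pairs that are not sharp are unconstrained. We treat the sharp pairs in decreasing order of height.
Suppose that all pairs of height greater than $\sigma$ have been treated. Divide $\R$ into half-open
bins of length $r\sigma^2$, and assign each sharp pair $e$ of height $\sigma$ to the bin containing the
midpoint of $I_e$. Two related pairs of height $\sigma$ lie in equal or adjacent bins. So we may treat
each maximal run of occupied bins separately.

\emph{Step 1: nearby bins receive compatible demands.}
Let $\mathcal P_j$ be the set of taller pairs that are related to some pair in bin $j$. Suppose that
$e$ and $e'$ lie in bins $j$ and $j'$ with $|j-j'|\le8$. Then $\delta^\flat(e,e')\le10r\sigma^2$, so
Lemma~\ref{lem:line} applies to them. If $p\sim e$ and $p'\sim e'$ are taller, their heights are at
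least $16\sigma$, and
\[
\delta^\flat(p,p')\le r\sigma\sigma_p+10r\sigma^2+r\sigma\sigma_{p'}\le r\sigma_p\sigma_{p'} .
\]
Thus $p\sim p'$, and $|\arg\ip{\zeta_p}{\zeta_{p'}}|\le1$ by induction.

Choose a pair in each bin $j$ of the run, and a unit vector $y_j$ on its complex line, so that
$\ip{y_j}{y_{j+1}}>0$ along the run. Let
\[
\Theta_j=\{\arg\ip{\zeta_p}{y_j}:p\in\mathcal P_j\}\subset\R/2\pi\mathbb Z,
\]
and put $\Theta_j=\emptyset$ outside the run. By Lemma~\ref{lem:line}, we can choose $c_2$ so that each
use of \eqref{eq:polygon} in this proof has error at most $0.01$. Apply \eqref{eq:polygon} to the cycle
$\zeta_p,y_j,\dots,y_{j'},\zeta_{p'}$. It shows that the points of any nine consecutive sets $\Theta_j$
are pairwise within $1.01$. Since $1.01<2\pi/3$, they lie in an arc of length at most $1.01$.

\emph{Step 2: halving the disagreement.}
If $\Theta_j\ne\emptyset$, let $\phi_j$ be the midpoint of the shortest arc containing
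$\Theta_{j-1}\cup\Theta_j\cup\Theta_{j+1}$. Between two successive such indices $j<j'$, interpolate in
equal steps along a shortest arc. Keep the value constant before the first and after the last such
index. If there is none, put $\phi_j=0$ throughout.

Each $\phi_j$ is within $0.505$ of every point of $\Theta_j$. Consecutive values are also within
$0.505$, by the following three cases.
\begin{itemize}[leftmargin=*,nosep]
\item If $j'=j+1$, the two values are midpoints of intersecting arcs inside an arc of length $1.01$.
\item If $2\le j'-j\le6$, a change of at most $1.01$ is spread over at least two steps.
\item If $j'-j\ge7$, each step is at most $\pi/7$.
\end{itemize}

For $e$ in bin $j$, choose $\zeta_e$ with $\arg\ip{\zeta_e}{y_j}=\phi_j$. By \eqref{eq:polygon},
$|\arg\ip{\zeta_e}{\zeta_f}|\le0.515$ for every $f\sim e$ of equal or greater height. This completes the
induction.
\end{proof}

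Let $\psi(e,f)\in[-\pi,\pi]$ be an argument of $\ip{\zeta_e}{\zeta_f}$, chosen so that
$\psi(f,e)=-\psi(e,f)$. If $w(a,b)\le\Omega$ for all $a,b\in\{e,f,p\}$, then
\begin{equation}
\label{eq:triangle}
|\psi(e,f)+\psi(f,p)+\psi(p,e)|\lesssim\Lambda\Omega .
\end{equation}
To see this, suppose first that $3\Omega\le c_3r$. By Lemma~\ref{lem:coarse} the sum has absolute value
at most $3<\pi$. By \eqref{eq:chi} and \eqref{eq:polygon} it is $O(\Lambda\Omega)$ modulo $2\pi$, so
\eqref{eq:triangle} holds. If $3\Omega>c_3r$, then $\Lambda\Omega\gtrsim1$ and the bound is trivial.

\begin{lemma}[Fine phases]
\label{lem:fine}
One can compute unit multiples $\widehat\zeta_e$ of the vectors $\xi_e$ such that
\[
|1-\ip{\widehat\zeta_e}{\widehat\zeta_f}|\lesssim\Lambda^2\,W(e,f)\qquad\text{for all pairs }e,f .
\]
\end{lemma}

\begin{proof}
We show that, for a large absolute constant $C_3$, the linear program
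\begin{equation}
\label{eq:lp}
|\phi_e-\phi_f-\psi(e,f)|\le C_3\Lambda^2\,W(e,f)\qquad\text{for all pairs }e,f
\end{equation}
has a real solution. By \eqref{eq:chi}, the vectors $\widehat\zeta_e=\cis(-\phi_e)\zeta_e$ then have the
stated property.

Fix a tree. Put $\Phi=0$ at the root and $\Phi(C)=\psi(p_C,p_{C^+})+\Phi(C^+)$ elsewhere. Define
\[
\phi_e^T=\psi(e,p_{C(e)})+\Phi(C(e)).
\]
Let $C$ be a cell containing $e$, and let $C'$ be $C$ or an ancestor of $C$. Then
$\delta(p_C,p_{C'})\le\max\{\lambda_C(p_C),\lambda_{C'}(p_{C'})\}$ and $\delta(e,p_C)\le\lambda_C(p_C)$.
By \eqref{eq:ref} and \eqref{eq:ref2},
\begin{equation}
\label{eq:chain}
w(p_C,p_{C'})\le2\eps_{C'}/\sigma_e,\qquad w(e,p_C)\le\eps_C/\sigma_e .
\end{equation}

Let $A=C(e,f)$. On the path from $C(e)$ up to $A$, list the distinct precisions
$\eps_0<\dots<\eps_J=\eps_A$ and their references $p_0,\dots,p_J$. Then
$\Phi(C(e))-\Phi(A)=\sum_j\psi(p_j,p_{j+1})$. By \eqref{eq:chain}, the triple $p_0,p_j,p_{j+1}$
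satisfies \eqref{eq:triangle} with $\Omega=2\eps_{j+1}/\sigma_e$. The precisions grow geometrically, so
\[
\Phi(C(e))-\Phi(A)=\psi(p_0,p_A)+O(\Lambda\,\eps_A/\sigma_e).
\]
Since $f\subset A$, \eqref{eq:ref2} gives $\eps_A/\sigma_e\le2w_T(e,f)$. Applying \eqref{eq:triangle} to
$e,p_0,p_A$, we obtain
\[
\phi_e^T-\Phi(A)=\psi(e,p_A)+O(\Lambda\,W_T(e,f)).
\]
The same holds with $e$ and $f$ exchanged. One more use of \eqref{eq:triangle}, on $e,p_A,f$, gives
$\phi_e^T-\phi_f^T=\psi(e,f)+O(\Lambda\,W_T(e,f))$. By \eqref{eq:frt}, the averages
$\phi_e=\E\,\phi_e^T$ solve \eqref{eq:lp}.
\end{proof}

\section{The algorithm and the main theorem}
\label{sec:main}

It remains to return to the plane. For each pair $e$, let $b(e)$ be a pair $b$ minimizing
$\delta(e,b)/\sigma_b$, and put
\begin{equation}
\label{eq:omega}
\omega_e=\ip{z_e}{\widehat\zeta_{b(e)}}\in\C=\R^2 .
\end{equation}

\begin{lemma}[Projection]
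\label{lem:project}
For all pairs $e,f$ we have
$|\operatorname{Re}(\omega_e\overline{\omega_f})-\ip{v_e}{v_f}|\lesssim\Lambda^2\,\delta(e,f)$.
\end{lemma}

\begin{proof}
Write $b=b(e)$, $b'=b(f)$ and $\delta=\delta(e,f)$. Put $\rho_e=\delta(e,b)/\sigma_b$ and
$\rho_f=\delta(f,b')/\sigma_{b'}$. Minimality gives
\[
\rho_e\le\delta_e/\sigma_e,\qquad \rho_e,\rho_f\le\delta/\max\{\sigma_e,\sigma_f\}.
\]
Since $\sigma_b\ge\delta_e/\rho_e$, it follows that
\[
\sigma_b\ge\sigma_*:=\max\{\sigma_e,\ \delta_e\sigma_f/\delta\}.
\]
Likewise $\sigma_{b'}\ge\sigma_f$. Note also that $\sigma_*\le\max\{\sigma_e,\sigma_f\}$. Using
$\delta(b,b')\le\rho_e\sigma_b+\delta+\rho_f\sigma_{b'}$, we get
\[
W(b,b')\le\frac{\rho_e}{\sigma_b}+\frac{\rho_f}{\sigma_{b'}}+\frac{\rho_e}{\sigma_{b'}}
+\frac{\delta}{\sigma_b\sigma_{b'}}+\frac{\rho_f}{\sigma_b}\le\frac{5\delta}{\sigma_*\sigma_f}.
\]
The two terms in the definition of $\sigma_*$ now give
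\begin{equation}
\label{eq:Wbb}
\sigma_e\sigma_f\,W(b,b')\le5\delta,\qquad \sigma_f^2\,\delta_e\,W(b,b')\le5\delta^2 .
\end{equation}

Write $z_e=\omega_e\widehat\zeta_b+z_e^\perp$ and $z_f=\omega_f\widehat\zeta_{b'}+z_f^\perp$. We have
$W(e,b)\le3w(e,e)$. So \eqref{eq:s1} and \eqref{eq:chi} give
\[
|\omega_e|\lesssim\sigma_e,\qquad
|z_e^\perp|\le\sqrt{c_0\delta_e}+h_e\,\chi(e,b)\lesssim\sqrt{\Lambda\delta_e},
\]
and the same bounds hold for $f$. Expand
\[
\ip{z_e}{z_f}=\omega_e\overline{\omega_f}\,\ip{\widehat\zeta_b}{\widehat\zeta_{b'}}
+\overline{\omega_f}\,\ip{z_e^\perp}{\widehat\zeta_{b'}}
+\omega_e\ip{\widehat\zeta_b}{z_f^\perp}+\ip{z_e^\perp}{z_f^\perp}.
\]
The first term is $\omega_e\overline{\omega_f}+O(\Lambda^2\delta)$, by Lemma~\ref{lem:fine} and
\eqref{eq:Wbb}. Because $z_e^\perp$ is orthogonal to $\widehat\zeta_b$, the second term has absolute
value $\lesssim\sigma_f|z_e^\perp|\,\chi(b,b')\lesssim\Lambda\delta$, by \eqref{eq:chi} and
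\eqref{eq:Wbb}. The third is symmetric to the second, and the fourth is $O(\Lambda\delta)$. Now apply
\eqref{eq:s2} and Lemma~\ref{lem:frame}.
\end{proof}

The vectors $\omega_e$ need not be differences of points. The last step repairs this. From here on,
inner products in $\R^2$ are real.

\begin{lemma}[Assembly]
\label{lem:assemble}
For a large absolute constant $C_4$, there is a map $y:X\to\R^2$ such that
\begin{equation}
\label{eq:convex}
|y_e-\omega_e|^2\le C_4\Lambda^5\delta_e,\qquad
|\ip{y_e-\omega_e}{\omega_e}|\le C_4\Lambda^5\delta_e\qquad\text{for all pairs }e .
\end{equation}
\end{lemma}

\begin{proof}
Fix a tree, and give each cell a representative point. A singleton represents itself. Any other cell
takes the representative of a child with the most points. On the path from the root to a point $x$,
the representative changes at most $\Lambda$ times, since each change at least halves the number of
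points in the cell. Let $y^T(x)$ be the sum of $\omega_{(x',x'')}$ over these changes from $x'$ to $x''$.

For a pair $e$, the difference $y_e^T-\omega_e$ is a signed sum of at most $2\Lambda+1$ vectors
$\omega_f$ with $f\subset C(e)$. The same signed sum of the vectors $v_f$ telescopes to zero. Expanding
inner products and using Lemma~\ref{lem:project}, we get
\[
|y_e^T-\omega_e|^2\lesssim\Lambda^4L_{C(e)},\qquad
|\ip{y_e^T-\omega_e}{\omega_e}|\lesssim\Lambda^3L_{C(e)} .
\]
Both left sides are convex in $y^T$. By \eqref{eq:frt}, the map $y=\E\,y^T$ satisfies \eqref{eq:convex}.
\end{proof}

Algorithm~\ref{alg:main} collects the steps. It never constructs a tree, since trees were needed only
to prove that its three convex programs are feasible.

\begin{algorithm}[ht]
\caption{Fitting distances in $\R^3$}
\label{alg:main}
\begin{algorithmic}[1]
\Require a table $d$, scaled to have integer entries, with largest entry $M$
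\If{$d$ embeds exactly in $\R^3$} \Return an exact embedding \EndIf
\State record a constant map as the first candidate
\For{$\mu=M,M/2,M/4,\dots$, down to a small constant times $M^{-9}$}
  \State rescale so that $\mu=1$; compute $\delta$, $u$, $g$ and the heights
    \Comment{Lemma~\ref{lem:frame}}
  \State find any solution $s$ of the parity equations \Comment{Section~\ref{sec:signs}}
  \State solve the semidefinite program \eqref{eq:s1}--\eqref{eq:s3} \Comment{Lemma~\ref{lem:sdp}}
  \State choose coarse phases, and refine them by solving \eqref{eq:lp}
    \Comment{Lemmas~\ref{lem:coarse} and~\ref{lem:fine}}
  \State compute the vectors \eqref{eq:omega}, and solve \eqref{eq:convex} for $y$
    \Comment{Lemmas~\ref{lem:project} and~\ref{lem:assemble}}
  \State if no step failed, record $x\mapsto(u(x),y(x))$, scaled back, as a candidate
\EndFor
\State \Return the candidate of least error
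\end{algorithmic}
\end{algorithm}

\begin{theorem}[Fitting distances in three dimensions]
\label{thm:main}
Algorithm~\ref{alg:main} runs in polynomial time and returns a map $X\to\R^3$ of error
$O(\log^5n)\cdot\opt_3(d)$. When $\opt_3(d)=0$, the exact embedding is given to any requested number of
bits.
\end{theorem}

\begin{proof}
\emph{A good guess exists.}
We claim that an integer table has either $\opt_3(d)=0$ or $\opt_3(d)\gtrsim M^{-9}$. Suppose that
$\opt_3(d)\le1$, and take any six points $x_0,\dots,x_5$. The $5\times5$ integer matrix with entries
\[
d(x_0,x_i)^2+d(x_0,x_j)^2-d(x_i,x_j)^2
\]
is entrywise within $O(M\opt_3(d))$ of a positive semidefinite matrix of rank at most $3$. Its entries
are $O(M^2)$. So corresponding principal minors of the two matrices differ by $O(M^9\opt_3(d))$.

If this bound is less than $1$, then by integrality all principal minors of the first matrix are
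nonnegative, and those of orders $4$ and $5$ vanish. Hence every six points embed exactly in $\R^3$,
and the same argument applies to smaller sets. A theorem of \citet{Menger1928} states that a distance
table embeds in $\R^3$ whenever all its subsets of at most six points do. This proves the claim.

The exact case is recognized and solved by factoring the Gram matrix. In every other case
$\opt_3(d)\le M$, so the loop tries some $\mu\in[\opt_3(d),2\opt_3(d)]$.

\emph{A good guess gives a good map.}
Rescale so that this $\mu$ is $1$. If $D\le4$, the constant map suffices. Otherwise the preceding lemmas
show that every step succeeds, whichever solutions were chosen in the earlier steps. By
\eqref{eq:convex} and Lemmas~\ref{lem:project} and~\ref{lem:frame},
\[
|y_e|^2=|\omega_e|^2+2\ip{y_e-\omega_e}{\omega_e}+|y_e-\omega_e|^2=g(e,e)+O(\Lambda^5\delta_e).
\]
Since $g(e,e)=\delta_e^2-u_e^2$, the map $F=(u,y)$ satisfies $|F_e|^2=\delta_e^2+O(\Lambda^5\delta_e)$.
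Dividing by $|F_e|+\delta_e$ gives $|F_e|=\delta_e+O(\Lambda^5)$. Finally $|\delta-d|\le1$, so $F$ has
error $O(\Lambda^5)$.

\emph{Time.}
There are $O(\log(2M))$ guesses. Each involves $O(n^8)$ parity equations and three convex programs with
$O(n^4)$ constraints. The coarse phases involve only occupied bins, of which there are $O(n^2)$ in all.
Every tolerance is at least an inverse polynomial in $M$, and the analysis is unaffected if the
tolerances are doubled. It therefore suffices to solve the programs, and to compute square roots and
angles, to polynomially many bits. The ellipsoid method does this in polynomial time \citep{GLS1988}.
\end{proof}

\section{Open questions}
\label{sec:open}

\paragraph{A constant factor in three dimensions.}
The logarithms in Theorem~\ref{thm:main} have two sources. We average over trees three times, and the
assembly sums along paths of logarithmic length and then squares. We do not know whether a
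constant-factor approximation exists in $\R^3$.

\paragraph{The exponent from dimension four on.}
Theorem~\ref{thm:hard} gives the exponent $1/8$ for every fixed $k\ge4$. The best exponent, and its
dependence on $k$, remain to be determined.

\end{document}
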